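\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\pp}{\operatorname{pp}}

\title{On the reduction map in the algebraic $K$-theory of Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
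Let $k$ be a perfect field of characteristic $p$. We determine the kernel of the reduction map $K_{2i-1}(W(k);\bZ_p)\to K_{2i-1}(W_n(k);\bZ_p)$ for all $i,n\geq 2$ with $p^n\neq 4$. We also determine the image of the stable homotopy groups of spheres in $K_*(W_n(k);\bZ_p)$, in all degrees if $p$ is odd and in all odd degrees if $p=2$.
\end{abstract}

\maketitle

\section{Introduction}
Fix a perfect field $k$ of characteristic $p$, and write $W=W(k)$, $W_n=W/p^n$ and $F=W[1/p]$. The $p$-adic $K$-groups of $k$ vanish in positive degrees, and the higher $p$-adic $K$-groups of $W$ are Galois cohomology groups of $F$. The rings $W_n$ in between are harder. Angeltveit \cite[Theorem C]{An} computed their $K$-groups through degree $2p-2$. He found that $K_{2i-1}(W_n;\bZ_p)\cong W_{(n-1)i}$ for $i\leq p-2$, and that $\alpha_1\in\pi_{2p-3}(S)$ is detected in $K(W_n)$ for every $n\geq 2$.

We find the form that these two statements take in arbitrary degree by determining the reduction map
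\[
 \rho: K_{2i-1}(W;\bZ_p)\longrightarrow K_{2i-1}(W_n;\bZ_p).
\]
Throughout, $n\geq 2$ and $i\geq 2$, and $v$ is the $p$-adic valuation.

The source of $\rho$ is $H^1(F,\bZ_p(i))$. Its torsion subgroup is cyclic, say of order $w_i$. For $p$ odd, $w_i=p^{1+v(i)}$ if $p-1$ divides $i$ and $w_i=1$ otherwise. For $p=2$, $w_i=2^{2+v(i)}$ if $i$ is even and $w_i=2$ otherwise. Put
\begin{equation}\label{eq:d}
 J=\Big\lfloor \frac{i+1-p^{n-1}}{(p-1)p^{n-2}}\Big\rfloor,\qquad
 d=\min_{0\leq L\leq J}\big(v(L!)+J-L\big),\qquad w_i'=\gcd(p^d,w_i),
\end{equation}
with $d=0$ if $J<0$.

\begin{lettertheorem}\label{t:A}
The torsion subgroup of $\ker\rho$ has order $w'_i$. The image of the unit map $\pi_{2i-1}(S)\to K_{2i-1}(W_n;\bZ_p)$ is cyclic, of order
\[
 \begin{cases}
 w_i/w_i' & \text{if $p$ is odd, or if $p=2$ and $i\equiv 0,1\pmod 4$},\\
 \max(1,w_i/2w_i') & \text{if $p=2$ and $i\equiv 2\pmod 4$},\\
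 1 & \text{if $p=2$ and $i\equiv 3\pmod 4$}.
 \end{cases}
\]
If $p$ is odd, the unit map is zero in positive even degrees.
\end{lettertheorem}

The unit map of a $\bZ/p^n$-algebra factors through $K(\bZ/p^n)$, so Theorem \ref{t:A} also gives the best upper bound that holds for all such algebras.

To describe the rest of the kernel we use the Bloch--Kato logarithm $\log:K_{2i-1}(W;\bZ_p)\to F$, whose kernel is the torsion subgroup. For $l\geq1$ define $h_{l,a}\in\bZ_p$ by
\[
 \sum_{a\geq 0}h_{l,a}u^a=(1-u)^{-nl}\prod_{s\geq 1}\big(1-p^{p^s-1}(1-u)^{p^s}\big)^{\lfloor (l-1)/p^s\rfloor-i},
\]
and put
\begin{equation}\label{eq:nu}
 \nu=\max\big\{\,nl-v((l-1)!)+a-v(h_{l,a}) \;:\; l\geq 1,\ a\geq 0,\ l+a\leq i\,\big\}.
\end{equation}
The term $(l,a)=(i,0)$ is
\[
 \nu_0=ni-v((i-1)!),
\]
and it is usually the largest. We have $\nu=\nu_0$ unless some product $(i-1)\cdots(i-t)$ with $t<i$ is divisible by $p^{(n-1)t+1}$, and we always have $\nu-\nu_0\leq\log_p i$. See Remark \ref{r:nu}.

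\begin{lettertheorem}\label{t:B}
Suppose $p^n\neq 4$. Then $\log(\ker\rho)=p^\nu W$. More precisely,
\[
 \ker\rho=\bZ/w_i'\oplus \exp(p^\nu W),
\]
where $\exp$ is the integral lift of the Bloch--Kato exponential constructed in Section \ref{s:exp}.
\end{lettertheorem}

This is a higher analogue of the identity $\log(1+p^nW)=p^nW$. At odd primes it gives the following description of the image.

\begin{lettertheorem}\label{t:C}
Suppose $p$ is odd and let $N=\nu-i-v((i-1)!)$. Thus $N=(n-1)i-2v((i-1)!)$ when $\nu=\nu_0$.
\begin{enumerate}
\item If $i\not\equiv 0,1\pmod{p-1}$, the image of $\rho$ is isomorphic to $W_N$.
\item If $k=\bF_q$, the image of $\rho$ has order $q^Nw_{i-1}/w_i'$.
\item If $k=\bF_p$, the image of $\rho$ is the direct sum of two cyclic groups, of orders $p^Nw_{i-1}/w_i$ and $w_i/w_i'$.
\end{enumerate}
\end{lettertheorem}

As a consequence we find the odd relative $K$-groups of $(\bZ_p,(p^n))$ and the orders of the even ones, see Corollary \ref{c:rel}.

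\begin{remark}
These results fall short of a calculation of $K_*(W_n)$. For $i>p$ the map $\rho$ is in general not onto, and we do not determine the structure of its cokernel. We also do not settle Theorem \ref{t:B} for $p^n=4$, where the estimates of Section \ref{s:kernel} fail.
\end{remark}

\subsection{Main proof ideas}
A class in $K_{2i-1}(W;\bZ_p)$ is an extension of prismatic $F$-crystals, and it lies in $\ker\rho$ exactly when the extension splits over $W_n$. A splitting is a power series $x\in F[[z]]$, and compatibility with Frobenius leaves only one candidate. The question is whether this candidate lies in the Breuil--Kisin cohomology $D\subset F[[z]]$ of $W_n$.

We show that membership in $D$ is tested by the integrality of an explicit family of coefficients (Lemma \ref{l:crit}). For a torsion class, $x$ is essentially $z^{i/(p-1)}/w_i$, and the test gives Theorem \ref{t:A}. For a class of infinite order, $x$ is meromorphic on the open unit disc, with prescribed principal parts along the divisors $z^{p^s}=p$. We write it as a Mittag-Leffler series and apply the residue theorem. Only the pole at $z=p$ turns out to matter, and it produces the number $\nu$.

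\subsection{Relations to previous work}
Before \cite{An}, Brun \cite{Br} computed $K_m(\bZ/p^n)$ for $m\leq p-3$, and Geisser \cite{Ge} studied $K_3(W_2(\bF_q))$. Antieau, Krause and Nikolaus \cite{AKN} gave an algorithm for each individual $K$-group of a finite chain ring. They also proved that $v_1$ has nilpotence order $(p^n-1)/(p-1)$ in the mod $p$ syntomic cohomology of $\bZ/p^n$ \cite[Theorem 1.8]{AKN}. This amounts to the part of Theorem \ref{t:A} which says when $w_i'=1$. Theorem \ref{t:A} can be read as the corresponding result modulo every power of $p$. Both refine the vanishing of $L_{K(1)}K(\bZ/p^n)$ proved by Bhatt, Clausen and Mathew \cite{BCM}.

Hahn, Levy and Senger \cite{HLS} computed the syntomic cohomology of $\bZ/p^n$ modulo $(p,v_1^{p^{n-2}})$ and proved that $K_*(\bZ_p)\to K_*(\bZ/p^n)$ is onto in even degrees. Krause and Senger \cite{KS} determined which even groups vanish. We know of no earlier description of $\ker\rho$ valid in all odd degrees.

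Our generators for $D$ are a variant of those in \cite[Section 3]{AKN}. The description of a crystalline extension by principal parts on the open disc comes from Kisin's work \cite{Ki}.

\subsection{Conventions}
We write $[s]=1+p+\dots+p^{s-1}$, and $\varphi$ for every Frobenius. We abbreviate $H=K_{2i-1}(W;\bZ_p)$. We use $v(m!)=\sum_{s\geq1}\lfloor m/p^s\rfloor\leq (m-1)/(p-1)$ for $m\geq 1$ without comment.

\section{A splitting criterion}\label{s:crit}
In this section we describe the prismatic cohomology of $W_n$ as a ring of power series. We then use it to test whether a class lies in $\ker\rho$.

\subsection{A prism for $W_n$}
Let $\fS=W[[z]]$ with $\varphi(z)=z^p$, and put
\[
 E=p-z,\qquad E_s=\varphi^s(E)=p-z^{p^s},\qquad P_m=\prod_{s\geq 0}E_s^{\lfloor m/p^s\rfloor}.
\]
Let $D$ be the derived prismatic cohomology of $W_n$ relative to the prism $(\fS,(E))$. By the Hodge--Tate comparison \cite{BS}, its derived reduction modulo $E$ is a free $W_n$-module. So $D$ is a bounded prism, namely the initial prism over $\fS$ in which $E$ divides $p^n$. Each $E_s$ divides $p^n$ in $D$ and hence is a unit in $D[1/p]$.

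\begin{prop}\label{p:D}
The element $z$ is nilpotent in $D/p$. The $\fS$-algebra $D$ embeds in $F[[z]]$, compatibly with $\varphi$, as the set of sums
\[
 \sum_{a\geq 0}c_a\beta_a,\qquad \beta_a=z^a/P_{\lfloor a/n\rfloor},\qquad c_a\in W,\quad c_a\to 0 .
\]
\end{prop}

\begin{proof}
Let $B=\fS[X]\{X/E\}^\wedge$ with $\varphi(X)=X^p$. This is flat over $\fS$ by \cite[Proposition 3.13]{BS} and \cite[Lemma 5.15]{Bh}, and $D=B/(X-z^n)$ by base change. Put $f_s=X^{p^s}/P_{p^s}$. Since $P_{p^{s+1}}=E^{p^{s+1}}\varphi(P_{p^s})=E_{s+1}P_{p^s}^p$, we have
\[
 \delta(f_s)=\frac{E^{p^{s+1}}-E_{s+1}}{p}\,f_{s+1},
\]
and the coefficient is a unit of $\fS$. Hence the $f_s$ lie in $B$ and generate it topologically. As $P_mP_{m'}$ divides $P_{m+m'}$, the elements $X^m/P_m$ span $B$ topologically over $\fS$.

The substitution $X\mapsto z^n$ sends them into a finitely generated $W$-submodule of $F[z]/z^r$ for each $r$. It therefore extends to $B$ and gives a map $D\to F[[z]]$.

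Let $b_m\in D$ be the image of $X^m/P_m$. For $m=p^n$ we have $z^{nm}=P_mb_m\equiv\pm z^{(n+1)m}b_m$ modulo $p$. Since $z$ lies in the Jacobson radical, $z^{nm}=0$ in $D/p$. So the $z^ab_m$ span $D/p$ over $k$. Modulo $p$ we have
\[
 z^nb_m\equiv\pm z^{[v(m+1)+1]}b_{m+1}.
\]
Apply this repeatedly to $z^ab_m$. Either the exponent of $z$ drops below $n$, or it becomes large enough to give zero. Thus the $z^ab_m$ with $a<n$ span $D/p$, and they span $D$ $p$-adically. Their images are the $\beta_a$, which have distinct orders in $z$. The result follows.
\end{proof}

For $f\in F[[z]]$ and $l\geq 1$ consider the condition
\[
 (C_l)\qquad \text{the coefficients of $P_{l-1}f$ in degrees less than $nl$ lie in $W$.}
\]
The series satisfying it form an $\fS$-module.

\begin{lemma}\label{l:crit}
An element of $D[1/p]$ lies in $D$ if and only if it satisfies $(C_l)$ for every $l\geq 1$.
\end{lemma}

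\begin{proof}
The series $P_{l-1}\beta_a$ lies in $W[z]$ if $a<nl$ and is divisible by $z^{nl}$ otherwise. So the conditions are necessary. If $f=\sum c_a\beta_a$ is not in $D$, take the least $a$ with $c_a\notin W$ and let $l=\lfloor a/n\rfloor+1$. The coefficient of $z^a$ in $P_{l-1}f$ lies in $c_a+W$, so $(C_l)$ fails.
\end{proof}

\subsection{$K$-theory classes as extensions}
Let $R$ be $W$ or $W_n$. The $p$-adic $K$-groups of $R$ agree with its topological cyclic homology in nonnegative degrees \cite{HM}. The syntomic complexes $\bZ_p(i)(R)$ of \cite{BMS} lie in degrees $0$, $1$ and $2$. Hence there is a natural isomorphism
\[
 K_{2i-1}(R;\bZ_p)\cong H^1(\bZ_p(i)(R)).
\]
For finite $k$ see \cite[Section 2.2]{AKN}. The bound on degrees for general $k$ follows by base change of Nygaard filtered prismatic cohomology along $\bZ_p\to W$.

Let $\mathrm{Ext}(R)$ be the group of extensions of $\cO$ by the Breuil--Kisin twist $\cO\{i\}$ in prismatic $F$-crystals on $R$.

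\begin{lemma}\label{l:ext}
There is a natural injection $H^1(\bZ_p(i)(R))\to\mathrm{Ext}(R)$. For $R=W$ it is bijective, and \'etale realization identifies both groups with $H^1(F,\bZ_p(i))$.
\end{lemma}

\begin{proof}
By \cite[Theorem 14.1]{BS}, $\bZ_p(i)$ is concentrated in degree $0$ locally for the quasisyntomic topology. By \cite[Section 7.4]{BL} it is then the sheaf of $\varphi$-invariant sections of $\cO\{i\}$. So a class in $H^1$ is a torsor under this sheaf. Since $F$-crystals satisfy quasisyntomic descent \cite[Section 2]{BS2}, the torsor defines an extension. The torsor is recovered as the sheaf of splittings, which proves injectivity.

By \cite[Theorem 5.6]{BS2}, \'etale realization is an equivalence between $F$-crystals on $W$ and lattices in crystalline representations. So $\mathrm{Ext}(W)$ injects into $H^1(F,\bZ_p(i))$. The composite $H\to H^1(F,\bZ_p(i))$ is the \'etale comparison map, which is bijective for $i\geq 2$ by \cite[Theorem 1.8]{BM}.
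\end{proof}

Let $\fS^1$ be the coproduct of two copies of $\fS$ in prisms over $W$, with coordinates $z_0,z_1$. It is flat over $\fS$, via $z=z_0$, and $E(z_1)/E(z_0)$ is a unit. The prism $\fS$ covers the final object of the prismatic topos of $W$ \cite[Section 2]{BS2}. By its universal property, $D$ does the same for $W_n$, with self-coproduct $D^1=D\widehat\otimes_\fS\fS^1$. The ring $D^1$ is $p$-completely flat over $D$, so it has no $p$-torsion.

Since $E(0)=p$, the module $\fS\{1\}$ has a generator $e$ with $\varphi(e)=e/E$. Write its descent datum as $e(z_1)=\epsilon\, e(z_0)$, with $\epsilon\in(\fS^1)^\times$. In the basis $e^i$, the Frobenius and the \v Cech differential of $\cO\{i\}$ are
\[
 \varphi_i(f)=E^{-i}\varphi(f),\qquad \partial f=\epsilon^if(z_1)-f(z_0).
\]
Given an extension over $W$, choose a lift of $1$ over $\fS$, and apply $1-\varphi$ and the \v Cech differential to it. This represents the class by a pair $(g,a)$. Here $g\in\fS[1/E]$, the element $a\in\fS^1$ is a \v Cech cocycle, and $\partial g=(1-\varphi_i)a$. Conversely every such pair defines a class in $H$.

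We say that $x\in D[1/p]$ \emph{bounds} $\kappa\in H$ if $(1-\varphi_i)x=g$ and $\partial x=a$ for some pair $(g,a)$ representing $\kappa$.

\begin{prop}\label{p:split}
If $x$ bounds $\kappa$, then $\rho(\kappa)=0$ if and only if $x\in D$.
\end{prop}

\begin{proof}
By Lemma \ref{l:ext}, $\rho(\kappa)=0$ if and only if the two equations have a solution in $D$. They can be checked after inverting $p$, because $D$ and $D^1$ have no $p$-torsion. Finally $1-\varphi_i$ is injective on $F[[z]]$, as one sees from the term of lowest degree, so $x$ is the only possible solution.
\end{proof}

\section{Torsion classes}
In this section we compute the exact power of $p$ that divides $z^j$ in $D$, and we prove Theorem \ref{t:A}.

For $j\geq 0$ let $J=\lfloor (j-[n-1])/p^{n-2}\rfloor$, and define $d(j)$ from $J$ as in \eqref{eq:d}. Then $d=d(j)$ when $i=(p-1)j$. The definition gives
\begin{equation}\label{eq:dbounds}
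 d(j)\geq\lfloor J/p\rfloor\qquad\text{and}\qquad d(j)\leq d(j-1)+1 .
\end{equation}

\begin{prop}\label{p:div}
We have $z^j\in p^{d(j)}D$. On the other hand, $z^j/p^{d(j)+1}$ fails $(C_l)$ for some $l\leq\max(1,j-n+2)$.
\end{prop}

\begin{proof}
For the first claim we may assume $J\geq 0$. Multiply out $P_{l-1}$. Consider a monomial obtained by choosing $p$ from $b_s$ of the factors $E_s$ for $s\leq n-1$, and by choosing $-z^{p^s}$ from $a_s$ of the factors $E_s$ for $s\geq n$. Put
\[
 b=b_{n-1},\qquad B=\sum_{s\leq n-2}b_s,\qquad A=\sum_{s\geq n}a_s,\qquad L=pb+p-1 .
\]
Since $b\leq\lfloor (l-1)/p^{n-1}\rfloor$, the coefficient of the monomial has valuation at least
\[
 B+b+v(b!)-A=v(L!)+B-A .
\]
Since $p^s\lfloor (l-1)/p^s\rfloor\geq l-p^s$, its degree is at least $nl-[n]-p^{n-2}(pb+B-p^2A)$. Suppose the degree is less than $nl-j$. As $j-[n]\geq (J-p)p^{n-2}$, we get
\[
 B-p^2A\geq J-L .
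\]
If $L\leq J$, the valuation is at least $v(L!)+J-L\geq d(j)$. If $L>J$, put $b'=\lfloor J/p\rfloor\leq b$. Then $p(b-b')+B-p^2A>-p$, which implies $b-b'+B-A\geq 0$. As $v(L!)\geq v(J!)+b-b'$, the valuation is at least $v(J!)\geq d(j)$. Lemma \ref{l:crit} now gives the first claim.

For the second claim, give $z$ the valuation $p^{2-n}$. The initial form of $E_s$ is $-z^{p^s}$ for $s<n-2$, it is $E_s$ for $s=n-2$, and it is $p$ for $s>n-2$. So the initial form of $P_{l-1}$ is
\[
 \pm p^{v(L!)}z^{m_l}\big(1-p/z^{p^{n-2}}\big)^{L},\qquad L=\Big\lfloor\frac{l-1}{p^{n-2}}\Big\rfloor,\quad m_l=\sum_{s\leq n-2}p^s\Big\lfloor\frac{l-1}{p^s}\Big\rfloor .
\]
Hence, if $\binom LB$ is prime to $p$, the coefficient of $P_{l-1}$ in degree $m_l-Bp^{n-2}$ has valuation exactly $v(L!)+B$. Note that $nl-m_l\geq l+n-1$, and that $nl-m_l=l+[n-1]$ when $p^{n-2}$ divides $l$.

Let $L$ be the largest index at which the minimum defining $d(j)$ is attained, and let $B=J-L$. If $J<0$, take $L=B=0$. Then $v((L+t)!/L!)>t$ for $1\leq t\leq B$. For $t=p^{v(L+1)}$ the left side equals $v(t!)<t$. So $B<p^{v(L+1)}$, and $\binom LB$ is prime to $p$.

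With $l=(L+1)p^{n-2}$ we obtain a coefficient of valuation $d(j)$ in degree
\[
 nl-[n-1]-(L+B+1)p^{n-2}<nl-j .
\]
If this $l$ exceeds $\max(1,j-n+2)$, replace it by that number and take $B=0$. The valuation does not increase, and the degree is still less than $nl-j$.
\end{proof}

\begin{lemma}\label{l:tors}
Suppose $i=(p-1)j$. Some generator of the torsion subgroup of $H$ is bounded by $y/w_i$, where
\[
 y=\begin{cases} z^j+2jz^{j-1} & \text{if $p=2$ and $j$ is even,}\\ z^j&\text{otherwise.}\end{cases}
\]
Moreover $y-z^j\in\gcd(p^{d+1},w_i)D$.
\end{lemma}

\begin{proof}
Let $(g,a)$ represent a generator. Then $w_i(g,a)=((1-\varphi_i)y',\partial y')$ for some $y'\in\fS$, and $y'\notin p\fS$ because the order is exactly $w_i$. So $\varphi(y')\equiv E^iy'$ modulo $w_i$.

The element $y$ satisfies the same congruence. Indeed $E^i\equiv z^i$ modulo $w_i$, unless $p=2$ and $j$ is even. In that case $E^i\equiv z^j(1+2jz^{-1}+2jz^{-2})$.

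Thus $y'/y$ is a $\varphi$-invariant unit of $(W/w_i)((z))$, so it lies in $(\bZ/w_i)^\times$. After changing the generator and the representing pair, we may take $y'=y$.

For the last claim let $p=2$ and let $j$ be even, so that $2j$ is a unit multiple of $w_i/2$. If $d\leq 1$ then $2^{d+1}$ divides $2j$. If $d\geq 2$ then $z^{j-1}\in 2D$ by \eqref{eq:dbounds} and Proposition \ref{p:div}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
For the first assertion we may assume $i=(p-1)j$. By Proposition \ref{p:split}, $r$ times the generator of Lemma \ref{l:tors} lies in $\ker\rho$ if and only if $ry\in w_iD$. By Proposition \ref{p:div} and the last claim of Lemma \ref{l:tors}, this happens if and only if $w_i$ divides $rp^d$. So the torsion subgroup of $\ker\rho$ has order $w_i'$.

The unit map sends $\pi_{2i-1}(S)$ to the torsion subgroup $H^0(F,\bQ_p/\bZ_p(i))$ of $H$ by the $p$-primary complex $e$-invariant \cite{Qu}. By \cite{Ad}, this is onto if $p$ is odd or $i\equiv 0,1$ modulo $4$. For $p=2$ its image has index two if $i\equiv 2$, and is zero if $i\equiv3$. This gives the stated orders.

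Finally, at an odd prime the positive even stems lie in the cokernel of the $J$-homomorphism, which maps to zero in $K_*(\bZ)$ by Mitchell's theorem \cite{Mi}.
\end{proof}

\begin{example}
Let $n=2$ and $p\geq 5$. The unit map is nonzero in degree $2j(p-1)-1$ exactly for $1\leq j\leq p$ and $j=2p$. Its image has order $p^2$ for $j=p$ and order $p$ in the other cases. For $\bZ/9$ it is nonzero exactly in the positive degrees $3,7,11,23,35$, with images of order $3,3,9,3,3$.
\end{example}

\section{An integral exponential}\label{s:exp}
In this section we write down a class with prescribed logarithm.

First we recall the logarithm. A class $\kappa\in H$ gives a crystalline extension $V$ of $\bQ_p$ by $\bQ_p(i)$. Since $1-p^{-i}\varphi$ is bijective on $F$, the element $1$ has a unique $\varphi$-invariant lift $\tilde 1\in D_{\mathrm{crys}}(V)$. Let $t^{-1}\otimes\zeta$ be the canonical generator of $D_{\mathrm{crys}}(\bQ_p(1))$. Then $\log\kappa$ is the unique $c\in F$ with
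\[
 \tilde 1+c\,(t^{-1}\otimes\zeta)^i\in V\otimes B_{\mathrm{dR}}^+ .
\]
Up to sign this is inverse to the exponential of \cite{BK}. It vanishes exactly when $V$ splits, that is, when $\kappa$ is torsion.

\subsection{Principal parts}
Let $\Lambda=E\prod_{s\geq 1}(E_s/p)$, a function on the open unit disc.

\begin{lemma}\label{l:horiz}
In the $E$-adic completion of $\fS^1[1/p]$ we have $\epsilon=\Lambda(z_1)/\Lambda(z_0)$. Consequently $\partial(\Lambda^{-i})=0$.
\end{lemma}

\begin{proof}
The descent datum commutes with Frobenius, so $\epsilon=\varphi(\epsilon)E(z_1)/E(z_0)$. By iteration it suffices to show that $\varphi^s(\epsilon)\to 1$ in $\fS^1/E^r$ for each $r$.

The unit $\epsilon$ is $1$ on the diagonal. So $\epsilon-1$ lies in the closure of the ideal generated by the $\delta^m(\omega)$, where $\omega=(z_1-z_0)/E$. In $(\fS^1/E^r)[1/p]$ we have $\varphi^s(\omega)=(z_1^{p^s}-z_0^{p^s})/E_s\to 0$. Each $\delta^m(\omega)$ is a rational polynomial without constant term in $\omega,\dots,\varphi^m(\omega)$. Hence $\varphi^s(\delta^m(\omega))\to 0$ as well, and the claim follows.
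\end{proof}

For $s\geq 0$ put $u=E_s/p$ and
\[
 \cA_s=W[[u]][z]/(z^{p^s}-p(1-u)).
\]
This is a subring of the completion of $F[z]$ at $E_s$, and $p$ is a unit multiple of $z^{p^s}$ in it. For $r\neq s$ the element $E_r$ is a unit multiple of $z^{p^{\min(r,s)}}$. Therefore
\begin{equation}\label{eq:local}
 p^s\Lambda\in z^{[s+1]}u\,\cA_s^\times,\qquad P_{l-1}\in z^{o_s(l)}u^{\lfloor (l-1)/p^s\rfloor}\cA_s^\times,
\end{equation}
where
\[
 o_s(l)=\sum_{r\geq 0}p^{\min(r,s)}\lfloor (l-1)/p^r\rfloor .
\]
An element $f\in\cA_s[1/pu]$ is uniquely a sum $\sum_m f_m(z)u^{m}$ with $\deg f_m<p^s$. We put $\pp_s(f)=\sum_{m<0}f_mu^m$. If $f\in \cA_s[1/u]$, then $\pp_s(f)\in (p/E_s)W[z,p/E_s]$. In particular
\begin{equation}\label{eq:pp}
 f\in z^{-p^s}\cA_s[1/u]\quad\Longrightarrow\quad \pp_s(f)\in E_s^{-1}W[z,p/E_s].
\end{equation}

\subsection{The Mittag-Leffler series}
Let $c\in F$ with $v(c)\geq pi/(p-1)$. Put $N_s=\max(0,s-n+1)$ and
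\[
 x_s'=\pp_s\big(z^{-N_s}\varphi^s(c)(p^s\Lambda)^{-i}\big),\qquad x_s=z^{N_s}x_s' .
\]
By \eqref{eq:local}, the argument of $\pp_s$ lies in $z^{\gamma_s-N_s}u^{-i}\cA_s$, where
\begin{equation}\label{eq:gamma}
 \gamma_s=p^sv(c)-i[s+1]=p^s\Big(v(c)-\frac{pi}{p-1}\Big)+\frac{i}{p-1}>0 .
\end{equation}
Since $N_s\leq p^s$, we get $x_s'\in E_s^{-1}W[z,p/E_s]$ from \eqref{eq:pp}.

\begin{prop}\label{p:exp}
The series
\[
 g=x_0+\sum_{s\geq 0}\big(x_{s+1}-\varphi_i(x_s)\big),\qquad a=\sum_{s\geq 0}\partial x_s
\]
converge in $E^{-i}\fS$ and in $\fS^1$, and $(g,a)$ represents a class $\exp(c)\in H$. This class is additive in $c$ and natural in $k$. After rescaling $e$ by a unit of $\bZ_p$, we have $\log\exp(c)=c$.
\end{prop}

\begin{proof}
Put $g_s=x_{s+1}-\varphi_i(x_s)$. We have $\varphi_i(\Lambda^{-i})=(p\Lambda)^{-i}$, so $g_s$ has no pole along $E_{s+1}$. Thus $E^ig_s$ is a polynomial lying in $z^{N_s}W[z,1/E_{s+1}]$. It therefore lies in $z^{N_s}W[z]$, and the series for $g$ converges.

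Next we show that $\partial x_s$, which a priori lies in $\fS^1[1/E_s]$, lies in $\fS^1$. For $s=0$ this follows from Lemma \ref{l:horiz}, since $x_0-c\Lambda^{-i}$ is regular along $E$ and $\fS^1/E^i$ has no $p$-torsion. By induction and flatness,
\[
 \partial x_{s+1}=\varphi_i(\partial x_s)+\partial g_s\in\fS^1[1/E]\cap\fS^1[1/E_{s+1}]=\fS^1 .
\]

Let $\fm=(p,z)\subset\fS$, and note that $z_1\in\fm\fS^1$. Then $p\,\partial x_s$ lies in $\fm^{N_s}\fS^1[p/E_s]\cap\fS^1$. The $\fm$-adic valuation of $p/E_s$ is zero, so $\fm^{N_s}\fS[p/E_s]\cap\fS=\fm^{N_s}$. By flatness $\partial x_s\in\fm^{N_s-1}\fS^1$ for $s\geq n$. So the series for $a$ converges. The identities required of $(g,a)$ follow by passing to the limit. Additivity and naturality are clear.

Map $\fS$ to $A_{\mathrm{inf}}$ by $z\mapsto[p^\flat]$. Let $M$ be the value of the extension on $A_{\mathrm{inf}}$, and let $m\in M$ be the chosen lift of $1$. We have $M\otimes B=V\otimes B$ for $B=B_{\mathrm{crys}}$ and for $B=B_{\mathrm{dR}}^+$, see \cite[Sections 4 and 5]{BS2}. The series $\sum\Lambda^ix_s$ converges on the open unit disc, and $\Lambda$ is a unit in $B_{\mathrm{crys}}$. So $m-(\sum x_s)e^i$ is an element of $V\otimes B_{\mathrm{crys}}$. By the definition of $(g,a)$ it is fixed by $\varphi$ and by the Galois group, so it equals $\tilde 1$. Adding $c(e/\Lambda)^i$ removes its pole along $E$.

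It remains to identify $e/\Lambda$. It is Galois invariant by Lemma \ref{l:horiz}, and $\varphi$ acts on it by $1/p$. So it is a $\bQ_p$-multiple of $t^{-1}\otimes\zeta$. The isomorphism $A_{\mathrm{inf}}\{1\}/E\cong (E)/(E)^2$ sends $\zeta$ to $t$ and $e$ to a generator, so the multiple is a unit.
\end{proof}

\section{The kernel and the image}\label{s:kernel}
In this section we decide when $\sum x_s$ lies in $D$, and we prove Theorems \ref{t:B} and \ref{t:C}. We assume $p^n\neq 4$ from now on.

\subsection{Residue estimates}
Suppose $v(c)\geq\nu_0-1$. Then
\[
 v(c)-\frac{pi}{p-1}\geq (n-1)i-1-\frac{2i-2}{p-1}\geq 0 .
\]
So $\exp(c)$ is defined, and \eqref{eq:gamma} gives
\begin{equation}\label{eq:gammabound}
 \gamma_s\geq\begin{cases}(n-2)ip^s+1&\text{if $p$ is odd,}\\ ((n-3)i+1)2^s+i&\text{if $p=2$.}\end{cases}
\end{equation}

\begin{lemma}\label{l:res}
An element $f\in W[z,1/E_s]$ satisfies $(C_l)$ if and only if, for every $a\geq 0$, the residue of $z^{a-nl}P_{l-1}f\,dz$ along $E_s$ lies in $W$.
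\end{lemma}

\begin{proof}
Condition $(C_l)$ says that the residues of these forms at $z=0$ lie in $W$. Their residues at infinity lie in $W$, because $-E_s$ is monic. The sum of all residues is zero.
\end{proof}

\begin{lemma}\label{l:first}
The element $x_0$ satisfies $(C_l)$ if and only if
\[
 v(c)\geq nl-v((l-1)!)+a-v(h_{l,a})\qquad\text{for }0\leq a\leq i-l .
\]
In particular $x_0\in D$ if and only if $v(c)\geq\nu$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:res}, $(C_l)$ says that the principal part of $cz^{-nl}P_{l-1}\Lambda^{-i}$ at $z=p$ lies in $W[1/E]$. Substituting $z=p(1-u)$ gives
\[
 z^{-nl}P_{l-1}\Lambda^{-i}=p^{v((l-1)!)-nl}\,E^{l-1-i}\sum_{a\geq 0}h_{l,a}(E/p)^a . \qedhere
\]
\end{proof}

\begin{remark}\label{r:nu}
Since $h_{l,a}\in\bZ_p$, the terms of \eqref{eq:nu} with $l=i-t$ are at most
\begin{equation}\label{eq:upper}
 \nu_0+v\big((i-1)\cdots(i-t)\big)-(n-1)t .
\end{equation}
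A product of $t$ consecutive positive integers has valuation at most $r+v((t-1)!)$, where $r$ is the largest valuation of a factor. This proves the statements about $\nu-\nu_0$ in the introduction. In particular $\nu=\nu_0$ for $i\leq p^n$. On the other hand $\nu>\nu_0$ when $p^{n+1}$ divides $i-1$, as the term $(l,a)=(i-1,0)$ shows.
\end{remark}

\begin{lemma}\label{l:tail}
Let $s\geq 1$. Then $x_s'$ satisfies $(C_l)$ for all $l$, except possibly when $p=2$, $s=1$, $l>i$ and $v(c)=\nu_0-1$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{l:res}. If $l>ip^s$, the forms have no pole along $E_s$. So let $l\leq ip^s$. By \eqref{eq:local} and \eqref{eq:pp}, their residues are integral provided that
\begin{equation}\label{eq:need}
 \gamma_s-N_s+p^s\geq nl-o_s(l).
\end{equation}

Suppose $s\geq n-1$. The terms $r\leq n-1$ of $o_s(l)$ show that the right side is at most $[n]$. We have $p^s-N_s\geq p^{n-1}$, and $\gamma_s\geq[n-1]$ by \eqref{eq:gammabound}. So \eqref{eq:need} holds.

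Suppose $s\leq n-2$. Then $N_s=0$, and the right side is at most $(n-s-1)l+[s+1]$. It is enough that
\[
 \gamma_s\geq (n-s-1)l+[s].
\]
This follows from \eqref{eq:gammabound} if $p$ is odd, or if $s\geq2$, or if $l\leq i$.

There remains the case $p=2$, $s=1$, $l\leq 2i$ and $v(c)\geq\nu_0$. Here $\gamma_1+2\geq(2n-5)i+6$. Including the term $r=2$ of $o_1(l)$, we find
\[
 nl-o_1(l)\leq (n-2)l+3-2\lfloor (l-1)/4\rfloor\leq (n-\tfrac52)l+5\leq(2n-5)i+5 . \qedhere
\]
\end{proof}

Thus $x_s\in z^{N_s}D$ for $s\geq 2$. Since $z$ is nilpotent in $D/p$, the series $x=\sum_s x_s$ converges in $D[1/p]$. Its sum bounds $\exp(c)$.

\begin{proof}[Proof of Theorem \ref{t:B}]
If $v(c)\geq\nu$, then $x\in D$ by Lemmas \ref{l:first} and \ref{l:tail}. So $\exp(p^\nu W)\subset\ker\rho$. In view of Theorem \ref{t:A}, it remains to show that $\log(\ker\rho)\subset p^\nu W$.

If not, some $\kappa\in\ker\rho$ has logarithm $c$ with $v(c)=\nu-1$. Write $\kappa=\exp(c)+\tau$ with $\tau$ torsion. Let $x_\tau$ be a multiple of $y/w_i$ that bounds $\tau$, taking $x_\tau=0$ if $\tau=0$. Then $x+x_\tau\in D$. By Lemma \ref{l:tail},
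\begin{equation}\label{eq:sum}
 x_0+x_\tau\ \text{ satisfies $(C_l)$ for all $l\leq i$.}
\end{equation}
By Lemma \ref{l:first}, $x_0$ fails one of these conditions. So $x_\tau\notin D$, and hence $i=(p-1)j$ and $p^d<w_i$.

By Proposition \ref{p:div} and Lemma \ref{l:tors}, $x_\tau$ fails $(C_l)$ for some $l\leq\max(1,j-n+2)$. We show that $x_0$ satisfies this particular condition, contradicting \eqref{eq:sum}. Put $t=i-l\geq 1$. By Lemma \ref{l:first} and \eqref{eq:upper}, it suffices that
\begin{equation}\label{eq:final}
 v\big((i-1)\cdots(i-t)\big)<(n-1)t .
\end{equation}
If $p$ is odd, then $t\geq j>v((i-1)!)$ and we are done.

Let $p=2$, so that $n\geq 3$. From \eqref{eq:dbounds} we get
\[
 v(w_i)>d\geq\lfloor (i+1)/2^{n-1}\rfloor-1 .
\]
Suppose $t\geq 2$, and let $r$ be the largest valuation of a factor in \eqref{eq:final}. The left side is at most $r+t-2$, so \eqref{eq:final} holds unless $r\geq (n-2)t+2$. In that case $v(i)\leq\log_2t$ and $i>2^r$. Hence
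\[
 d\geq 2^{r-n+1}-1\geq 2^t-1\geq 2+\log_2t\geq v(w_i),
\]
which is impossible.

Finally suppose $t=1$. If $l$ is odd, \eqref{eq:final} is clear. If $l$ is even, then $w_i=2$, so $d=0$ and $i<2^n$. Thus $v(l)\leq n-1$. Also $h_{l,1}\equiv nl\equiv 0$ modulo $2$. Both bounds in Lemma \ref{l:first} are then at most $\nu_0-n+v(l)\leq\nu-1$, so $x_0$ again satisfies $(C_l)$.
\end{proof}

\subsection{The image}
Let $p$ be odd. For $k=\bF_q$, Bloch and Kato \cite[Theorem 4.2]{BK} computed the volume of $H$. In our notation their result says that the lattice $\log H\subset F$ has volume
\begin{equation}\label{eq:BK}
 q^{-i-v((i-1)!)}\,w_{i-1}/w_i
\end{equation}
for the Haar measure giving $W$ volume $1$.

\begin{lemma}\label{l:lattice}
If $i\not\equiv 0,1\pmod{p-1}$, then $\log H=p^i(i-1)!\,W$ for every perfect field $k$.
\end{lemma}

\begin{proof}
The group $H$ is torsion free and $p$-complete, and $H/p\subset H^1(F,\bF_p(i))$. By Kummer theory the latter is the eigenspace of $F(\zeta_p)^\times/p$ for the $(1-i)$th power of the cyclotomic character. By the assumption on $i$, exactly one step of the unit filtration contributes. So the eigenspace is naturally isomorphic to $k$.

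Let $r$ be the largest integer such that $\exp(p^\nu W)\subset p^rH$ for all $k$. Define an injection $\theta:W\to H$ by $\theta(c)=p^{-r}\exp(p^\nu c)$. It induces a natural additive map $\bar\theta:k\to H/p\subset k$, which is nonzero for some $k$. Evaluating on transcendental elements shows that $\bar\theta$ is a Laurent polynomial in $\varphi$ with coefficients in $\bF_p$.

If $k$ is algebraically closed, $\bar\theta$ is therefore onto. Then $\theta$ is bijective, so $\bar\theta$ is injective. The Laurent polynomial must then be a monomial. Hence $\theta$ is bijective for every $k$, and $\log H=p^{\nu-r}W$. The exponent is given by \eqref{eq:BK} for $k=\bF_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:C}]
By Theorem \ref{t:B}, the image of $\rho$ is an extension of $(\log H)/p^\nu W$ by a cyclic group of order $w_i/w_i'$. So (1) follows from Lemma \ref{l:lattice}, and (2) follows from \eqref{eq:BK}.

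For (3), write $H=\bZ_p\oplus\bZ/w_i$. It suffices to show that $\exp(p^\nu\bZ_p)$ lies in the first summand, and we may assume $i=(p-1)j$. Then $\exp$ is defined on $p^{pj}\bZ_p$. Since $v(i!)<j$, we have
\[
 \nu-pj\geq j-v((i-1)!)\geq 1+v(i)=v(w_i).
\]
So $\exp(p^\nu\bZ_p)\subset w_iH$, which is contained in the first summand.
\end{proof}

\begin{cor}\label{c:rel}
For $p$ odd and $i,n\geq 2$ we have
\[
 K_{2i-1}(\bZ_p,(p^n);\bZ_p)\cong\bZ_p\oplus\bZ/w_i'
\]
and
\[
 |K_{2i-2}(\bZ_p,(p^n);\bZ_p)|=w_i'\,p^{\,2v((i-1)!)-(\nu-\nu_0)} .
\]
\end{cor}

\begin{proof}
Reduction is onto in even degrees \cite[Theorem 7.1]{HLS}, so the first group is $\ker\rho$. The group $K_{2i-2}(\bZ_p;\bZ_p)$ has order $w_{i-1}$. By the long exact sequence, the second group has order
\[
 \frac{|K_{2i-1}(\bZ/p^n;\bZ_p)|}{|K_{2i-2}(\bZ/p^n;\bZ_p)|}\cdot\frac{w_{i-1}}{|\operatorname{im}\rho|}.
\]
The first factor is $p^{(n-1)i}$ by \cite[Theorem B]{An}. The second is $w_i'/p^N$ by Theorem \ref{t:C}.
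\end{proof}

\begin{example}
Let $k$ be finite, $p$ odd and $i\leq p$. Then $N=(n-1)i$ and $w_i'=1$. Comparing orders with \cite[Theorems B and C]{An} shows that $\rho$ is onto in this range.

For $\bZ/9$, the image of $\rho$ in degrees $5$, $9$ and $13$ is cyclic of order $81$, $81$ and $243$. The machine calculations of \cite{AKN0} give $\bZ/81$, $\bZ/3\oplus\bZ/81$ and $(\bZ/3)^2\oplus\bZ/243$ for the full $3$-adic groups.
\end{example}

\end{document}
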